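# Bose particles on a lattice. The phonon pole of the ground state in the thermodynamic limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** We treat the three-dimensional Bose–Hubbard gas at zero temperature, with a coupling constant inversely proportional to a density parameter $\rho$. This parameter is large but fixed, while the volume tends to infinity. We prove that at large distances and times the one-particle Green function converges to that of a free massless phonon field with a renormalized speed of sound. In particular, the momentum distribution has the $1/|k|$ singularity predicted by Gavoret and Nozières, with an exact asymptotic coefficient, and the phase of the condensate has Gaussian fluctuations. The proof uses neither perturbation theory nor spatial reflection positivity.

**Summary of contents**

- Section 1 introduces the model and states the results.
- Section 2 recalls facts on stable polynomials and derives the correlation inequalities we need.
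- Section 3 explains the strategy, which is a flow in a symmetry-breaking source.
- Section 4 controls this flow and then removes the source.
- Section 5 proves the a priori bounds and a variance inequality used in Section 4.

## 1. Interacting Bose gas in the thermodynamic limit

Bogoliubov [Bo] predicted that the long-wavelength excitations of a condensed Bose gas are phonons. His approximation has been justified in limits where the box is tied to a small parameter: the mean field limit [Se, LNSS], a joint limit of large density and large volume [DN], and the Gross–Pitaevskii limit [BBCS]. In a fixed box, Pizzo [Pi] constructed the ground state by a convergent expansion, and an expansion in $1/N$ was obtained in [BPS]. The introduction of [Pi, Part II] singles out the thermodynamic limit and the exact structure of the ground state as open problems.

At fixed coupling and infinite volume, perturbation theory around Bogoliubov's state is infrared divergent. Gavoret and Nozières [GN] argued that the Green function nevertheless has a simple phonon pole. Benfatto [Be] established this order by order in renormalized perturbation theory, in three dimensions and with an ultraviolet cutoff; see also [CDPS, CG]. Steps towards a nonperturbative construction are taken in [BFKT], and the first correction to the speed of sound is computed in [DP].

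Condensation in the thermodynamic limit is known for hard-core lattice bosons at half filling [KLS], and a proof for dilute hard spheres has recently appeared [OA]. These results do not determine the asymptotics of the Green function. Here we determine it for a gas whose ultraviolet cutoff is a lattice. To our knowledge this is the first nonperturbative version of Benfatto's result.

### 1.1 The Hamiltonian and the main results

Let $\Lambda=(\mathbb Z/L\mathbb Z)^3$. On the bosonic Fock space over $\ell^2(\Lambda)$, with vacuum $\Omega$ and $n_x=a_x^*a_x$, consider

$$H=\sum_{\langle xy\rangle}(a_x-a_y)^*(a_x-a_y)+\frac U2\sum_x n_x(n_x-1)-g\sum_x n_x-\sum_x h_x(a_x+a_x^*),\qquad U=\frac g\rho . \tag{1.1}$$

Here $g>0$, and $U\propto1/\rho$ as in [Pi]. The source $h_x>0$ selects the phase of the condensate. The ground state $\Psi$ is unique and positive in the occupation basis. We write $E$ for its energy, $\hat H=H-E$, and $m_x=\langle a_x\rangle$.

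In the two theorems the source is constant, $h_x\equiv h$, and we write $m_h$ for $m_x$. For real $u\in C_c^\infty(\mathbb R^3)$ put $u_R(x)=u(x/R)$ and

$$a_R(u)=R^{-2}\sum_x u_R(x)\,(a_x-m_h).$$

The symbol $X\to X_\infty$ means $\lim_{R\to\infty}\limsup_{h\downarrow0}\limsup_{L\to\infty}|X-X_\infty|=0$. Thus the thermodynamic limit is taken first, the source is removed next, and the large-distance limit comes last.

**Theorem 1.1.** *For every $g>0$ there is $\rho_0$ such that for each $\rho\ge\rho_0$ there are constants $m,\kappa,\rho_s>0$ with the following properties. Set $c_s=\sqrt{2\rho_s/\kappa}$ and*

$$\mathcal W(u,\tau)=\frac{m^2}{\kappa}\int\frac{d^3k}{(2\pi)^3}\,|\hat u(k)|^2\,\frac{e^{-c_s|k|\tau}}{2c_s|k|}.$$

1. *$m_h\to m$, and $m^2\ge\rho/2$.*
2. *For every $\tau\in\mathbb C$ with $\operatorname{Re}\tau\ge0$,*
$$\langle a_R(u)^*e^{-R\tau\hat H}a_R(u)\rangle\to\mathcal W(u,\tau),\qquad\langle a_R(u)\,e^{-R\tau\hat H}a_R(u)\rangle\to-\mathcal W(u,\tau).$$
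3. *The law of the phase field $\frac{i}{2m}(a_R(u)^*-a_R(u))$ in the ground state converges to the centered Gaussian law of variance $\mathcal W(u,0)/m^2$.*

Purely imaginary $\tau$ gives real-time propagation with speed $c_s$. At $\tau=0$, part 2 says that the momentum distribution satisfies the Gavoret–Nozières law

$$n(k)\sim\frac{m^2c_s}{4\rho_s|k|}\qquad(k\to0)$$

in the sense of rescaled test functions.

With the source present we obtain asymptotics that are pointwise in the momentum. Let $\theta_x=a_x^*-a_x$ and $G_h(x,\tau)=\langle\theta_0\Psi,e^{-|\tau|\hat H}\theta_x\Psi\rangle$. Let $\hat G_h(p)$, $p=(k,\omega)$, be its Fourier transform.

**Theorem 1.2.** *For $\rho\ge\rho_0$ the limit $L\to\infty$ of $\hat G_h$ exists. There is $\beta>0$ such that, as $h\downarrow0$ and uniformly for $|p|^{2+\beta}\le h$,*

$$\hat G_h(k,\omega)=\frac{4m^2\,(1+o(1))}{\kappa\omega^2+2\rho_s|k|^2+2mh}.$$

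**Remark 1.3.** The constants $\kappa$ and $\rho_s$ play the roles of compressibility and superfluid density. We construct them as limits of response coefficients. We do not prove that they equal the corresponding thermodynamic derivatives, and we do not treat the continuum gas.

**Notation**

1. $C,c$ are positive constants independent of $L$, $h$, $R$ and of the parameters $\ell,t$ introduced below. They may depend on $g$ and, except in Section 5.1, on $\rho$.
2. We set $a^+=a^*$, $a^-=a$ and $\theta(u)=\sum u_x\theta_x$. Semicolons denote truncated expectations.
3. $B_x$ is the cube of odd side $\ell$ centered at $x$, and $A_x^\pm=\ell^{-3}\sum_{z\in B_x}a_z^\pm$. A prescribed value of $\ell$ is rounded to an odd integer.
4. For a configuration $n\in\mathbb N_0^\Lambda$, $n+x$ has one more particle at $x$, and $D_x\varphi(n)=\varphi(n+x)-\varphi(n)$.
5. A source profile is *admissible* if $\sqrt\rho L^{-2}\le h_x\le\sqrt\rho$ for all $x$.

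## 2. Stable polynomials and the Lee–Yang property: Review of results

A polynomial is *stable* if it does not vanish when all its variables lie in the open upper half-plane. We use the following facts; see the survey [Wa].

- **(F1)** Each of the following operations maps a stable polynomial to a stable one or to zero: differentiation; setting a variable to a real value; linear substitutions with positive coefficients; multiplication by a stable polynomial; the operator $1+w\partial_z$, with $w$ a new variable; the map $z^j\mapsto q^{j^2}z^j$ for $0<q<1$; taking the multi-affine part.
- **(F2)** A real stable multi-affine $P$ satisfies $\partial_iP\,\partial_jP\ge P\,\partial_i\partial_jP$ at all real points [Br].
- **(F3)** Let $P$ be homogeneous and stable with nonnegative coefficients. The component $\mathcal C$ of the real set $\{P\ne0\}$ that contains the positive orthant is a convex cone. For $e\in\mathcal C$ and real $v$, the polynomial $s\mapsto P(e+sv)$ has only real zeros [Ga].
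- **(F4)** A real stable polynomial in two variables equals $\pm\det(z_1S_1+z_2S_2+S_0)$ with real symmetric matrices and $S_1,S_2\ge0$ [BB]. A real polynomial in two variables that equals $1$ at the origin, and has only real zeros on each real line through the origin, equals $\det(1+z_1S_1+z_2S_2)$ with real symmetric matrices [HV].

### 2.1 Time-dependent sources

The Lee–Yang argument below adapts those of [SF, LS]. Related zero-freeness has recently been used to prove spectral gaps for spin systems [RT, BGLW].

Let $\mathbf h=(h^+,h^-)$ be positive, piecewise continuous functions of $(x,\tau)$ that equal the profile $h_x$ outside a bounded time interval. Define

$$Z(\mathbf h)=\Big\langle\Psi,\ \mathcal T\exp\int d\tau\sum_{x,\pm}(h_x^\pm(\tau)-h_x)\,a_x^\pm(\tau)\ \Psi\Big\rangle . \tag{2.1}$$

Here $\tau$ is imaginary time, and later times stand to the right. Normalized time-ordered expectations are denoted by $\langle\cdot\rangle_{\mathbf h}$, and $m^\pm_x(\tau)=\langle a_x^\pm(\tau)\rangle_{\mathbf h}$. We call $\mathbf h$ *$t$-close* to $h$ if $e^{-t}\le h^\pm/h\le e^t$. A *field* is a nonnegative combination of the $a^+_x(\tau)$ only, or of the $a_x^-(\tau)$ only.

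Replace $\Psi$ by $e^{-TH}\Omega$ and use the Trotter formula, with factors $1+\varepsilon h^\pm_\alpha a^\pm_{x_\alpha}$ for the sources. This gives polynomials in the $h_\alpha^\pm$. After normalization they converge locally uniformly, first as $\varepsilon\to0$ and then as $T\to\infty$. Indeed, all matrix elements are nonnegative and dominated by those for $U=0$, and $H$ has compact resolvent.

Multiply such a polynomial by $\prod_\alpha 1/h^+_\alpha$. The result is a polynomial $P$ in the variables $(1/h^+_\alpha,h^-_\alpha)$ with nonnegative coefficients. It is homogeneous by particle number conservation. In the representation $a_x^*=z_x$, $a_x=\partial_{z_x}$, each Trotter factor is an operation listed in (F1), so $P$ is stable. The same holds if further fields are inserted, or if everything to the left of a given time is replaced by $\langle\Omega|a^n$.

Let $X$ be a creation field and $Y$ an annihilation field. Adding one more source variable for $X$ or $Y$ shows that

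$$\langle X\rangle\ \text{and}\ 1/\langle Y\rangle\ \text{are homogeneous of degree one in }(1/h^+,h^-)\text{ and preserve the closed upper half-plane.}\tag{2.2}$$

By homogeneity they preserve every sector of opening less than $\pi$.

**Lemma 2.1.** *Let $X,Y,W$ be fields.*

- **(a)** *$\langle X;Y\rangle$ is nonpositive if $X,Y$ have the same type and nonnegative otherwise, also in the presence of inserted fields. Moreover $\sum_\pm\int\sum_xh_x^\pm|\langle X;a_x^\pm\rangle|\,d\tau=\langle X\rangle$.*
- **(b)** *Changing the sources by factors in $[e^{-t},e^t]$ changes the expectation of a product of $j$ fields by a factor in $[e^{-jt},e^{jt}]$. If $h^\pm$ is multiplied by $e^{z\phi^\pm}$ with $|\phi^\pm|\le1$, each $z$-derivative of $\log\langle X\rangle$ at real $z$ is bounded by a universal constant.*
- **(c)** *Adding the source term $sY$ multiplies $Z$ by $e^{\alpha_0s}\prod_i(1+\alpha_is)$ with all $\alpha_i\ge0$. For $s\geq0$ it changes $\langle X\rangle$ by at most $s|\langle X;Y\rangle|$.*
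- **(d)** *Let $0\le w\le\varepsilon h^\pm$ with $\varepsilon\le\frac12$, and let $\Xi=\int\sum w\,(a^--a^+)$. Then*
$$\log Z(h^+-w,h^-+w)-\log Z(\mathbf h)=\langle\Xi\rangle+\tfrac12\langle\Xi;\Xi\rangle(1+O(\varepsilon)).$$
- **(e)** *$\langle X;Y;W\rangle^2\le4\,|\langle X;Y\rangle\langle X;W\rangle\langle Y;W\rangle|$.*

*Now let $X$ create and $Y$ annihilate, and put $v=|\langle X;X\rangle|+2\langle X;Y\rangle+|\langle Y;Y\rangle|$.*

- **(f)** *$|\langle e^{zX+z'Y}\rangle|\le\exp\big(\operatorname{Re}(z\langle X\rangle+z'\langle Y\rangle)+\frac v2\max(|z|,|z'|)^2\big)$. The left side is nonzero if $\operatorname{Re}z,\operatorname{Re}z'>0$.*
- **(g)** *If $\mathbf h'$ differs from $\mathbf h$ by factors in $[e^{-1},e]$, then $\langle X;Y\rangle_{\mathbf h'}\le C\sqrt v\,(\langle X\rangle_{\mathbf h}+\sqrt v)$.*

*Parts (a)–(c) also hold with left vector $\langle\Omega|a^n$.*

*Proof.* We argue for the polynomials and then pass to the limit.

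The functions in (2.2) increase in each variable. Together with Euler's identity this gives (a) and the first claim of (b). For the second claim, note that $|\operatorname{Im}\log\langle X\rangle|\le|\operatorname{Im}z|$ when $|\operatorname{Im}z|<\pi/2$.

In (c), the polynomial in $s$ has real zeros and nonnegative coefficients. By (2.2), partial fractions give

$$\langle X\rangle_s-\langle X\rangle_0=\pm s\Big(c_0+\sum_i\frac{c_i}{1+\alpha_is}\Big),\qquad c_i\ge0. \tag{2.3}$$

In (d), the polynomial $s\mapsto Z(h^+-sw,h^-+sw)$ has only real zeros, and none with $|s|<1/\varepsilon$. Factor it and expand the logarithm.

For (e), add $z_1X+z_2Y+z_3W$ to the sources and reverse the sign of the variables that multiply creation fields. The result is real stable in $z$. Apply (F2) to its multi-affine part at $z_1=z_2=0$. This gives a nonnegative quadratic polynomial in $z_3$. Its discriminant is $\langle X;Y;W\rangle^2-4|\langle X;Y\rangle\langle X;W\rangle\langle Y;W\rangle|$.

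For (f), (F4) gives $\langle e^{zX+z'Y}\rangle=\det(1+\operatorname{diag}(-z,z')S)$ for a symmetric $2\times2$ block matrix $S$. Comparing second-order terms shows that $\|S\|_{HS}^2=v$. Now use $|\det(1+K)|\le\exp(\operatorname{Re}\operatorname{tr}K+\frac12\|K\|_{HS}^2)$. The last claim holds because a homogeneous stable polynomial has no zeros in the product of right half-planes.

For (g), the numbers $\alpha_i$ in (c) are at most $\sqrt v$ at $\mathbf h$. Thus $(\mathbf h,s)\in\mathcal C$ for $s>-1/\sqrt v$. Since $\mathcal C$ is a convex cone containing the positive orthant, $\alpha_i\le e\sqrt v$ at $\mathbf h'$. Take $s=1/\sqrt v$ in (2.3). By (b) and (c),

$$\frac{s\langle X;Y\rangle_{\mathbf h'}}{1+e}\le\langle X\rangle_{\mathbf h',s}\le e\langle X\rangle_{\mathbf h,s}\le e\big(\langle X\rangle_{\mathbf h}+\sqrt v\big).\qquad\square$$

### 2.2 The world-line process

Let $\Psi_\tau$ be the part of (2.1) to the right of time $\tau$, and put $f(n)=f_\tau(n)=\langle\Omega,a^n\Psi_\tau\rangle$. Define $f'$ likewise from the part to the left. Set

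$$r_x(n)=\frac{f(n+x)}{f(n)},\qquad r'_x(n)=\frac{f'(n+x)}{f'(n)},\qquad V(n)=\sum_x\Big[\frac U2n_x(n_x-1)+(6-g)n_x\Big].$$

Expanding in the hopping and source terms writes $f_\tau(n)$ as an integral over histories of labelled particles. A history has weight $\exp(-\int(V-E))$, times $1$ per hop, $h^-$ per birth and $h^+$ per death.

The normalized weights define a Markov jump process with marginal $\mu(n)\propto f(n)f'(n)/n!$. The rates $c_e$ of the jumps $n\to n^e$ are

- $n_xf(n-x+y)/f(n)$ for a hop from $x$ to a neighbor $y$;
- $h^-_yr_y(n)$ for a birth at $y$;
- $h^+_xn_xf(n-x)/f(n)$ for a death at $x$.

We write $\mathbb E,\mathbb P$ for this process and $\nabla_e\varphi=\varphi(n^e)-\varphi(n)$. We also put $\mathcal D=\partial_\tau+\sum_ec_e\nabla_e$. We shall use

$$(n_x+1)\,\mu(n+x)=r_xr'_x\,\mu(n). \tag{2.4}$$

If $\mathbf h$ is $t$-close to $h$, then by Lemma 2.1(b) both $r$ and $r'$ are within a factor $e^{t}$ of their common static value.

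In the static case a direct computation gives, for real $\varphi$,

$$\mathcal E(\varphi):=\langle\varphi\Psi,\hat H\varphi\Psi\rangle=\sum_{\langle xy\rangle}\mathbb E\,r_xr_y(D_x\varphi-D_y\varphi)^2+\sum_xh_x\mathbb E\,r_x(D_x\varphi)^2 ,$$

and $\langle\varphi\Psi,\theta_x\Psi\rangle=\mathbb E\,r_xD_x\varphi$. Hence

$$\langle\theta(u)\Psi,\hat H^{-1}\theta(u)\Psi\rangle=\sup_\varphi\frac{|\sum_xu_x\,\mathbb E\,r_xD_x\varphi|^2}{\mathcal E(\varphi)}. \tag{2.5}$$

## 3. Infrared behavior of the ground state: Outline of the proof

By Lemma 2.1(a), $G_h\ge0$ and $\hat G_h(0)=2m_h/h$. Therefore

$$y_h(p):=2m_hh-h^2\hat G_h(p)=h^2\int d\tau\sum_xG_h(x,\tau)\big(1-\cos(k\cdot x+\omega\tau)\big) \tag{3.1}$$

is a negative definite function of $p$. The proof consists of four operations.

1. We prove an infrared bound together with moment bounds on $r_x^{\pm1}$. This is the only place where $\rho$ must be large.
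2. We prove a variance inequality of Brascamp–Lieb type [BL] for the world-line process. It implies that a small modulation of the source rotates the order parameter but hardly changes the product $m^+m^-$. This is a rigorous form of the conservation of the modulus of Patashinskii and Pokrovskii [PP].
3. Rigidity of the modulus yields $\partial_hy_h\approx y_h^2/(2mh^2)$, with errors that are summable over dyadic scales. Hence $1/y_h\approx1/(2mh)+1/\Gamma(p)$, where $\Gamma$ does not depend on $h$. By (3.1), $\Gamma(p)/|p|^2$ is almost monotone along dyadic rays, so it converges. The Lévy–Khintchine formula then forces the limit of $\Gamma$ to be a quadratic form.
4. We lower the source from $h\approx R^{-2}$ to zero without changing correlations at scale $R$. During this operation a weak auxiliary source is kept around the test function.

## 4. Rigorous derivation of the phonon pole

Throughout, $t$ is smaller than a constant depending on $g$ and $\rho$. When $t=0$ we read $e^{-1/\sqrt t}$ as $0$.

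**Proposition 4.1.** *There is $\rho_0(g)$ such that the following holds for $\rho\ge\rho_0$ and every admissible profile.*

**(a)** *We have $\rho/2\le m_x^2\le C$ and*

$$\langle\theta(u)\Psi,\hat H\theta(u)\Psi\rangle\le C\|u\|_2^2,\qquad\langle\theta(u)\Psi,\hat H^{-1}\theta(u)\Psi\rangle\le C\|u\|_{6/5}^2,\qquad\|\theta(u)\Psi\|^2\le C\|u\|_2\|u\|_{6/5}.$$

**(b)** *If $\mathbf h$ is $t$-close to $h$ and $h_x\ge e^{-1/\sqrt t}$, then $\mathbb E(r_x^j+r_x^{-j})\le C_j$ for every $j$ and at all times.*

**Outline of the proof.** Moment bounds on $r_x^{\pm1}$ give the infrared bound, by (2.5) and Sobolev's inequality. Conversely, the infrared bound and Lemma 2.1(f) show that a small block average of $r$ is very unlikely, which gives the moment bounds. A continuity argument closes this loop. The details are in Section 5.1.

Put $M^\pm_x=\langle A_x^\pm(\tau)\rangle_{\mathbf h}$ and $P_x=\langle A_x^+A_x^-(\tau)\rangle_{\mathbf h}$. For any such quantity, $\delta$ denotes its value at $\mathbf h$ minus its value at $h$.

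**Proposition 4.2.** *Let $h$ be admissible and $\rho\geq\rho_0$.*

**(a)** *If $O$ is $\sum_xu_xA_x^+A_x^-$ minus its expectation, then $\langle O\Psi,\hat H^{-1}O\Psi\rangle\le C\ell^4\|u\|_2^2$.*

**(b)** *Let $\mathbf h$ be $t$-close to $h$, and let $S\subset\Lambda$ be such that $h\ge e^{-1/\sqrt t}$ on $\bigcup_{x\in S}B_x$. Then*

$$\int d\tau\sum_{x\in S}|\delta P_x|^2\le C\ell^4\int d\tau\sum_{x,\pm}h_x\,|\log(h_x^\pm/h_x)|^2 .$$

**Outline of the proof.** Stability makes a certain two-particle kernel positive definite at every configuration. A Bochner identity for this kernel bounds the response to gauge-invariant perturbations. The details are in Section 5.2.

**Corollary 4.3.** *If $\mathbf h$ is $t$-close to an admissible $h$, then*

$$|\delta(M_x^+M_x^-)|\le|\delta P_x|+C\ell^{-1}. \tag{4.1}$$

*If moreover $h^\pm=h\mp w$ with $w\ge0$, and $|\delta M_x|:=|\delta M_x^+|+|\delta M^-_x|$, then*

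$$|\delta M_x^++\delta M_x^-|\le C\big(|\delta P_x|+\ell^{-1/2}|\delta M_x|+|\delta M_x|^2\big). \tag{4.2}$$

*Proof.* We have $M^+M^-=P-\langle A^+;A^-\rangle$. At $h$, Proposition 4.1 gives $v\le C\ell^{-2}$ for the pair $A^+,A^-$. By Lemma 2.1(g), $0\le\langle A^+;A^-\rangle\le C/\ell$ at all $t$-close sources. This proves (4.1).

Along the path $h\mp sw$, $0\le s\le1$, both source changes increase $M^+$ and decrease $M^-$. Lemma 2.1(e) therefore gives

$$|\partial_s\langle A^+;A^-\rangle|\le C\ell^{-1/2}\big(\partial_sM^+-\partial_sM^-\big).$$

Integrate in $s$ and expand $\delta(M^+M^-)$ to obtain (4.2). $\square$

### 4.1 The flow in the source

In this subsection $h\le1$ is constant and $L$ is large depending on $h$.

**Lemma 4.4.** *We have $0\le y_h(p)\le\min(2m_hh,\,C|p|^2)$ and $\hat G_h(p)\le C\min(\omega^{-2},\ |k|^{-2}+h^{-2/3})$.*

*Proof.* With $\theta^{(k)}=\sum_xe^{ik\cdot x}\theta_x$,

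$$\hat G_h(p)=2|\Lambda|^{-1}\langle\theta^{(k)}\Psi,\hat H(\hat H^2+\omega^2)^{-1}\theta^{(k)}\Psi\rangle .$$

Hence $0\le\hat G_h(p)\le\min(C\omega^{-2},\hat G_h(k,0))$.

Test (2.5), in its complex form, with $\varphi=\sum e^{-ik\cdot x}n_x$. This gives $\hat G_h(k,0)\ge2m_h^2/(m_hh+C|k|^2)$, so $y_h(k,0)\le C|k|^2$.

Let $N_0$ be the particle number minus its mean. Then $\hat HN_0\Psi=h\theta^{(0)}\Psi$. Proposition 4.2(a) with $\ell=1$ gives

$$y_h(0,\omega)\le2\omega^2|\Lambda|^{-1}\langle N_0\Psi,\hat H^{-1}N_0\Psi\rangle\le C\omega^2 .$$

By (3.1), $\sqrt{y_h}$ is subadditive, so $y_h(p)\le C|p|^2$.

It remains to bound $\hat G_h(k,0)$. Put $\psi_x=D_x\varphi$, and let a bar denote the average over $B_x$. Then

$$\sum_xe^{ik\cdot x}r_x\psi_x=\sum_xe^{ik\cdot x}r_x(\psi_x-\bar\psi_x)+m_h\sum_x\overline{e^{ik\cdot x}}\,\psi_x+\sum_x\eta_x\psi_x,\qquad\eta_x=\overline{e^{ik\cdot x}(r_x-m_h)} .$$

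By Proposition 4.1(b) and the Cauchy–Schwarz inequality, the expectations of the first two terms are at most $C\ell\sqrt{|\Lambda|\mathcal E(\varphi)}$ and $C|k|^{-1}\sqrt{|\Lambda|\mathcal E(\varphi)}$.

Since $\operatorname{Cov}(r_x,r_y)=\langle a_x^*;a_y\rangle\ge0$, we have $\mathbb E|\eta_x|^2\le C\ell^{-2}$. Hence $\mathbb E|\eta_x|^2/r_x\le C/\ell$, and the third term contributes at most $C(\ell h)^{-1/2}\sqrt{|\Lambda|\mathcal E(\varphi)}$. Choose $\ell=h^{-1/3}$ and use (2.5). $\square$

*Proof of Theorem 1.2 and of part 1 of Theorem 1.1.* Below, sources are modified only for $\tau\in[0,T]$, and $\operatorname{Av}$ is the average over $\Lambda\times[0,T]$. We always let $T\to\infty$ first. The Hamiltonian has a gap at fixed $L$ and $h$, so times outside $[0,T]$ do not contribute to these averages.

**STEP I) The thermodynamic limit.** Let $p\ne0$, $\phi=\cos(k\cdot x+\omega\tau)$ and $h^\pm=he^{\mp t\phi}$. Put $F(h,t)=(T|\Lambda|)^{-1}\log Z$. By Lemma 2.1(b), uniformly in $L$,

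$$F(h,t)=\tfrac14t^2y_h(p)+O(ht^3). \tag{4.3}$$

Switching off one hopping bond changes the total pressure $|\Lambda|F-E$ by at most $C$. This follows from Lemma 5.1 and Lemma 2.1(b). Cut $\Lambda$ into large cubes. For $\omega\neq0$ the phase of $\phi$ in each cube can be absorbed in a time shift. Hence the pressure per site converges as $L\to\infty$.

By (4.3), $y_h(p)$ converges for $\omega\neq0$. It then converges for all $p$, because $\sqrt{y_h}$ is uniformly Lipschitz by Lemma 4.4. Likewise $m_h=-\partial_hE/(2|\Lambda|)$ converges, since it is equicontinuous in $h$. From now on $y_h$ and $m_h$ also denote these limits.

**STEP II) The equation in $h$.** Choose $\ell=h^{-1/6}$ and $t=h^{1/18}$. For all sources that are $t$-close to $h$, Proposition 4.2(b) and (4.1) give

$$\operatorname{Av}|M^+M^--m_h^2|\le Ch^{1/6}. \tag{4.4}$$

Taking $h^\pm=h'$ constant gives $|m_{h'}-m_h|\le Ch^{1/6}$ for $|\log(h'/h)|\le t$. Summing these increments gives $m_h=m+O(h^{1/9})$. This proves part 1 of Theorem 1.1.

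Now take the sources of Step I, with $|k|\le h^{1/4}$. Put $b_\pm=e^{\mp t\phi}M^\pm$. Since $m^\pm-m_h=O(t)$,

$$\partial_hF=\operatorname{Av}(e^{t\phi}m^-+e^{-t\phi}m^+-2m_h)=\operatorname{Av}(b_++b_--2m_h)+O(t^2\ell|k|).$$

We use the identity

$$b_++b_-=2\sqrt{M^+M^-}+\frac{(b_--b_+)^2}{(\sqrt{b_-}+\sqrt{b_+})^2}.$$

Linear response and Lemma 2.1(b) give $b_--b_+=t\phi\,y_h(p)/h+O(t^2+t\ell|k|)$. With (4.4) we obtain

$$\partial_hF=\frac{t^2y_h(p)^2}{8mh^2}+O(t^3).$$

Integrate over a dyadic interval at fixed $t$ and compare with (4.3). For $h\le h'\le2h$,

$$y_{h'}(p)-y_h(p)=\int_h^{h'}\frac{y_s(p)^2}{2ms^2}\,ds+O(h^{19/18}). \tag{4.5}$$

**STEP III) Solution of the equation.** Without its error term, (4.5) is solved by $2mh\Gamma/(2mh+\Gamma)$. Choose $C_1$ so large that $y_h(p)\le mh$ at $h=C_1|p|^2$. Define $\Gamma(p)\in[0,C|p|^2]$ by matching this solution with $y_h(p)$ at that value of $h$.

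The integrand in (4.5) has Lipschitz constant at most $C/s$ as a function of $y$. Gronwall's inequality therefore gives a small $\beta>0$ such that

$$y_h(p)=\frac{2mh\,\Gamma(p)}{2mh+\Gamma(p)}+O(|p|^{2+1/18}),\qquad\hat G_h(p)=\frac{4m^2}{2mh+\Gamma(p)}+O(|p|^{-2+1/18}) \tag{4.6}$$

for $|p|^{2+\beta}\le h\le|p|^{2-\beta}$. At $h=|p|^{2+\beta}$, Lemma 4.4 gives $\hat G_h(p)\le C|p|^{-2}$. Hence $\Gamma(p)\ge c|p|^2$ for small $p$.

**STEP IV) Identification of $\Gamma$.** Put $h_j=2^{-j(2-\beta/2)}$ and

$$\Gamma_j(q)=4^j\Gamma(2^{-j}q),\qquad y^{(j)}(q)=4^jy_{h_j}(2^{-j}q).$$

By (4.6), $\Gamma_j-y^{(j)}=O(2^{-j\beta/2})$ locally uniformly on $\mathbb R^4\setminus\{0\}$. By (3.1), $y^{(j)}(2q)\le4y^{(j)}(q)$. Therefore

$$\Gamma_{j-1}(q)=\tfrac14\Gamma_j(2q)\le\Gamma_j(q)+O(2^{-j\beta/2}).$$

The sequence $\Gamma_j(q)$ is bounded, so it converges to some $\Gamma_\infty(q)\ge c|q|^2$. The convergence is locally uniform, because the functions $\sqrt{y^{(j)}}$ are uniformly Lipschitz.

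The limit is continuous and negative definite, and $\Gamma_\infty(2q)=4\Gamma_\infty(q)$. By the Lévy–Khintchine formula it is a quadratic form plus a term that is $o(|q|^2)$ at infinity. The scaling relation forces this term to vanish. By the lattice symmetries, $\Gamma_\infty(k,\omega)=\kappa\omega^2+2\rho_s|k|^2$ with $\kappa,\rho_s>0$.

Thus $\Gamma(p)/\Gamma_\infty(p)\to1$ as $p\to0$, and (4.6) proves Theorem 1.2 for $h\le|p|^{2-\beta}$. For larger $h$ the claim follows from $y_h(p)\le C|p|^2=o(h)$. $\square$

### 4.2 Removal of the source

*Proof of parts 2 and 3 of Theorem 1.1.* Moments are polynomials in $u$, so by polarization we may assume $0\le u\le1$.

Let $S$ be a cube of side $CR$ that contains the $R$-neighborhood of the support of $u_R$. With $\ell_1=R^{1/10}$, let $\zeta=\ell_1^{-3}\sum_{x\in S}1_{B_x}$, where the cubes $B_x$ have side $\ell_1$. Then $\zeta=1$ on the support of $u_R$. For the profile $h+s\zeta$, with $h$ constant, define

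$$J(h,s;\omega)=2R^{-5}\langle\theta(u_R)\Psi,\hat H(\hat H^2+\omega^2)^{-1}\theta(u_R)\Psi\rangle .$$

By Proposition 4.1, $0\le J\le C$. We fix

$$\beta'=\min(\beta/2,\,1/20),\qquad h_1=R^{-2-\beta'},\qquad s_0=R^{-2-1/50},\qquad s_1=R^{-7/2}.$$

**STEP I) The probe.** Add to this profile the sources $\mp w$, where $w=\sigma u_R(x)(1+\cos\omega\tau)1_{[0,T]}(\tau)$ and $ts/8\le\sigma\le ts/4$. Let $\Pi=T^{-1}\log Z$. For $\omega\neq0$, Lemma 2.1(d) gives, as $T\to\infty$,

$$\Pi=-\tfrac12\sigma^2R^5\big[J(h,s;0)+\tfrac12J(h,s;\omega)+O(t)\big]. \tag{4.7}$$

For $\omega=0$ the bracket is $4J(h,s;0)+O(t)$. A bound on the variation of $\Pi$ at fixed $\sigma$ therefore controls the variation of $J$, uniformly in $\omega$.

Both sources lie between $h$ and $h+2s\zeta$. By Lemma 2.1(a) and (c), for any block size $\ell$,

$$|\delta M_x|\le Cs\,\psi_x ,$$

where $\psi$ is the block average of $\zeta*\int G_h(\cdot,\tau)d\tau$. For $\varrho\ge C(R+\ell)$ we have

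$$\psi_x\le CR^2,\qquad\sum_x\psi_x\le\frac{CR^3}h,\qquad\sum_{|x|>\varrho}\psi_x\le\frac{CR^3}{h^2\varrho^2},\qquad\sum_x\psi_x^2\le C\big(h^{-2/3}R^5+h^{-1/2}R^6\big). \tag{4.8}$$

These bounds are obtained as follows.

- For the first, use $G_h\ge0$ to dominate the value at $x$ by an average over a cube of side $R$, with $\zeta$ replaced by the indicator of a larger cube. Then apply Proposition 4.1(a).
- The second is the identity $\hat G_h(0)=2m_h/h$.
- The third follows from $y_h(k,0)\le C|k|^2$, by averaging (3.1) over $|k|\le C/\varrho$.
- For the fourth, use Plancherel's identity. The momenta with $\hat G_h(k,0)\le Ch^{-2/3}$ contribute at most $Ch^{-2/3}R^5$, by Proposition 4.1(a). At the other momenta $\hat G_h(k,0)\le C\min(|k|^{-2},h^{-1})$, by Lemma 4.4.

Finally, Proposition 4.2(b) bounds the time average of $\sum_{x\in S'}|\delta P_x|$ by $C|S'|^{1/2}\ell^2t(sR^3)^{1/2}$. This applies to each set $S'$ used below.

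**STEP II) Changing the auxiliary source.** Let $h\le h_1$ and $s_1\le s\le s_0$, and take $\ell=\ell_1$. The derivative $\partial_s\Pi$ is the time average of $\sum_{x\in S}(\delta M_x^++\delta M_x^-)$. By (4.2) and (4.8), over a dyadic interval of $s$ the quantity $\Pi$ changes by at most

$$Cs\big[R^{3/2}\ell^2t(sR^3)^{1/2}+\ell^{-1/2}sR^5+s^2R^7\big].$$

By (4.7), $J$ changes by at most

$$C\Big(t+\frac{\ell^2}{t\sqrt s\,R^2}+\frac{\ell^{-1/2}+sR^2}{t^2}\Big)\le C\big(t+t^{-2}R^{-1/50}\big).$$

Take $t=R^{-1/150}$. On the relevant cubes the profile is at least $R^{-4}$, so Proposition 4.2(b) applies. There are $O(\log R)$ dyadic intervals. Hence

$$J(h,s_0;\omega)-J(h,s_1;\omega)=o(1)\qquad(R\to\infty), \tag{4.9}$$

uniformly in $h\le h_1$ and $\omega$.

**STEP III) Changing the constant source.** Keep $s=s_0$ and let $h\le h_1$. Take $\ell=h^{-1/20}$ and $\varrho=h^{-7/12}$. Now $\partial_h\Pi$ is the time average of $\sum_{x\in\Lambda}(\delta M_x^++\delta M_x^-)$. Use (4.2) for $|x|\le\varrho$, and the third bound in (4.8) elsewhere. Over a dyadic interval of $h$, the quantity $\Pi$ changes by at most

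$$Ch\Big[\varrho^{3/2}\ell^2t(sR^3)^{1/2}+\frac{sR^3}{h}\Big(\ell^{-1/2}+\frac1{h\varrho^2}\Big)+s^2\big(h^{-2/3}R^5+h^{-1/2}R^6\big)\Big].$$

We have $sR^3\ge1$, $sR^2\ge h^{1/100}$ and $R\sqrt h\le h^{\beta'/5}$. So $J$ changes by at most $C(t+t^{-2}h^{\beta'/5})$. Take $t=h^{\beta'/15}$. The errors are summable over all dyadic scales below $h_1$. Together with (4.9), this gives

$$J(h,s_1;\omega)-J(h_1,s_1;\omega)=o(1), \tag{4.10}$$

uniformly in $h\le h_1$ and $\omega$.

**STEP IV) Switching off the auxiliary source.** Let $X$ and $Y$ be fields $\sum u_R(x)a_x^\pm$ at two given times. Pass from $h$ to $h+s_1\zeta$ by raising first $h^+$ and then $h^-$. On each leg $\langle X\rangle$ and $\langle Y\rangle$ are monotone. By Lemma 2.1(c) and (4.8), their total variation is at most $Cs_1R^5=CR^{3/2}$. By Lemma 2.1(e),

$$\big|d\sqrt{|\langle X;Y\rangle|}\big|\le|d\langle X\rangle|+|d\langle Y\rangle| .$$

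Initially $|\langle X;Y\rangle|\le CR^4$. Hence $\langle X;Y\rangle$ changes by $O(R^{7/2})$. It follows that

$$K_R(\tau)=R^{-4}\langle\theta(u_R)\Psi,e^{-R|\tau|\hat H}\theta(u_R)\Psi\rangle$$

differs by $o(1)$ between the profiles $h$ and $h+s_1\zeta$, uniformly in $\tau$ and $h\le h_1$.

The Fourier transform of $K_R$ is $J(h,s;\omega/R)$. By (4.10), when integrated against a Schwartz function of $\tau$, $K_R$ has the same limit for all constant sources $h\le h_1$. At $h=h_1$, Theorem 1.2 and the bound $\hat G_h\le C\omega^{-2}$ give, for $\omega\ne0$,

$$J(h_1,0;\omega/R)\longrightarrow\int\frac{d^3k}{(2\pi)^3}\frac{4m^2|\hat u(k)|^2}{\kappa\omega^2+2\rho_s|k|^2}.$$

By Proposition 4.1(a), the functions $K_R$ are uniformly bounded and uniformly Lipschitz. Hence $K_R(\tau)\to4\mathcal W(u,\tau)$ for every $\tau\ge0$. By the continuity theorem for Laplace transforms, the corresponding spectral measures converge weakly. This extends the limit to $\operatorname{Re}\tau\ge0$.

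**STEP V) The longitudinal field.** Let $h$ be constant and put $\mathcal L(u)=\sum u_x(a_x+a_x^*-2m_h)$. Fix $\ell$, and let $\bar u$ be the block average of $u_R$. Let $O$ be as in Proposition 4.2(a), with coefficients $u_R$. Expanding $A_x^+A_x^-$ around $m_h$ gives

$$m_h\|\mathcal L(\bar u)\Psi\|^2=\langle O\Psi,\mathcal L(\bar u)\Psi\rangle-\sum_xu_R(x)\langle A_x^+;A_x^-;\mathcal L(\bar u)\rangle .$$

The double commutator formula and Lemma 5.1 give $\langle O\Psi,\hat HO\Psi\rangle\le C_\ell R^3$. With Proposition 4.2(a), this yields $\|O\Psi\|^2\le C_\ell R^3$. By Lemma 2.1(e), the last sum is at most $C\ell^{-1}\|\theta(\bar u)\Psi\|^2\le CR^4/\ell$.

The signs in Lemma 2.1(a) give $\|\mathcal L(w)\Psi\|\le\|\theta(|w|)\Psi\|$ for all real $w$. In particular $\|\mathcal L(u_R-\bar u)\Psi\|\le C\ell R$. Since $\ell$ is arbitrary,

$$R^{-2}\|\mathcal L(u_R)\Psi\|\to0. \tag{4.11}$$

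Now $2R^2a_R(u)=\mathcal L(u_R)-\theta(u_R)$ and $2R^2a_R(u)^*=\mathcal L(u_R)+\theta(u_R)$. Part 2 follows from Step IV and (4.11).

**STEP VI) Gaussian fluctuations.** The use of Lee–Yang zeros here is in the spirit of [Ne]. Put

$$\mathcal G_R(z,z')=\langle e^{za_R(u)^*}e^{z'a_R(u)}\rangle .$$

By Lemma 2.1(f), $|\mathcal G_R|\le e^{C(|z|^2+|z'|^2)}$, so these functions form a normal family.

The derivative $(\partial_z+\partial_{z'})\mathcal G_R$ inserts $R^{-2}\mathcal L(u_R)$. Since $[a_R(u),a_R(u)^*]=O(1/R)$, we may commute this operator to the right. The Cauchy–Schwarz inequality and (4.11) then show that the derivative tends to zero. Every limit is therefore a function of $z-z'$.

By Lemma 2.1(f) and Hurwitz's theorem, this function has no zeros, because $z-z'$ covers $\mathbb C$ when $\operatorname{Re}z,\operatorname{Re}z'>0$. It is entire of order at most two, so it is the exponential of a quadratic polynomial. By part 2 it equals $\exp(-\frac12\mathcal W(u,0)(z-z')^2)$. Taking $z'=-z$ proves part 3, with convergence of all moments. $\square$

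## 5. Appendix

### 5.1 Proof of Proposition 4.1

In this subsection constants do not depend on $\rho$, which is large. The profile is admissible, and $\mathbf h$ is $t$-close to it with $t\le c/\rho$.

**Lemma 5.1.** *In the ground state $\langle n_x\rangle\le C\rho$. This remains true if the hopping amplitudes are changed within $[0,3]$ and the sources within $[0,3\sqrt\rho]$, with $V$ unchanged. Moreover $\mathbb Ee^{cn_x/\rho}\le2$. If $\mathcal J$ is the number of jumps that touch a set $B$ during a time interval of length $\tau_0$, then $\mathbb E\,2^{\mathcal J}\le e^{C\rho\tau_0|B|}$.*

*Proof.* Let $x$ maximize $\nu=\langle n_x\rangle$. The inequality $\langle a_x\Psi,\hat Ha_x\Psi\rangle\ge0$ gives $U(\nu^2-\nu)\le C\nu+3\sqrt{\rho\nu}$. Hence $\nu\le C\rho$.

Lemma 2.1(f) with $v\le C\rho$ and Cauchy's estimate give $\langle a_x^{*j}a_x^j\rangle\le j!\,(C\rho)^j$. Lemma 2.1(b) extends this to $\mathbf h$, which gives the exponential moment.

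Let $K$ be the sum of the hopping and source terms of $-H$ that touch $B$. The factorial moments of $\mathcal J$ are time-ordered moments of these terms. By Lemma 2.1(b),

$$\mathbb E\,2^{\mathcal J}\le\langle\Psi,e^{-\tau_0(\hat H-2K)}\Psi\rangle .$$

By the first claim and the Feynman–Hellmann formula, $\hat H-2K\ge-C\rho|B|$. $\square$

**Lemma 5.2.** *Let $q\ge\max(\rho^2,\ell^2)$, and let $x,z$ lie in a common cube of side $\ell$. Outside an event of probability $Ce^{-c\sqrt q}$, we have $f(n+z)\ge h_zq^{-C}f(n)$ and, if $n_z\ge1$,*

$$f(n-z+x)\ge q^{-C\ell}f(n),\qquad f(n-z)\ge h_zq^{-C}f(n).$$

*Proof.* Let the present time be $0$. Let $\tau_0=q^{-4}$, and let $B$ be the cube of radius $2q$ around $z$. Call a history *good* if all occupations in $B$ are initially at most $q$, and at most $q$ jumps touch $B$ during $[0,\tau_0]$. By Lemma 5.1, $\mathbb P(\text{good}\mid n)\ge\frac12$ outside an event of the stated probability.

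In a good history, tag a particle that starts at $z$. It does not leave $B$ before time $\tau_0$. Compress its trajectory on $[0,\tau_0]$ affinely to $[\tau_0/q,\tau_0]$. During $[0,\tau_0/q]$, let it travel from $x$ to $z$ along a fixed lattice path of length $j\le3\ell$. This produces a history that starts at $n-z+x$, and the original history can be recovered from it.

The inserted jump times contribute the volume $(\tau_0/q)^j/j!$. The compression has Jacobian at least $(1-1/q)^q$. The integral of $V$ changes by at most $Cq\tau_0$, and a source weight changes by a factor at most $e^{2t}$. Hence

$$f(n-z+x)\ge q^{-C\ell}\,\mathbb P(\text{good}\mid n)\,f(n).$$

For $f(n-z)$, let the tagged particle be born at $z$ during $[0,\tau_0/q]$ instead. This map is at most $(q+1)$-to-one. For $f(n+z)$, let the additional particle die at $z$ during $[0,\tau_0]$. $\square$

For $A\geq1$, we say that a profile satisfies $\mathfrak H(A)$ if, for all $x$ and all $\ell\le L$,

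$$m_x^2\ge\rho/4,\qquad\|\theta(\ell^{-3}1_{B_x})\Psi\|^2\le A\ell^{-2}.$$

**Lemma 5.3.** *Assume $\mathfrak H(A)$, and let $\ell\le\ell_0:=\min(L,\,c(\rho t)^{-1/2})$. Outside an event of probability $Ce^{-c\rho\ell^2/A}$, the averages of $r_z(n)$ and of $n_zf(n-z)/f(n)$ over $z\in B_x$ both exceed $\sqrt\rho/8$.*

*Proof.* Let $\bar r$ be the first average, and let $M\ge\sqrt\rho/2$ be its static mean. By Lemma 2.1(a) and (e), passing from $h$ to $\mathbf h$ changes $\sqrt v$, for the pair $A_x^\pm$, by at most $Ct\sqrt\rho$. Hence $v\le\bar v:=CA\ell^{-2}$ at $\mathbf h$. Put $s=M/(4\bar v)$ and $\lambda=se^{2\pi i/3}$. Note that $sM\le C\rho\ell^2$.

By Lemma 2.1(c),

$$\mathcal Z(\lambda):=\frac{(e^{\lambda A_x^-}f)(n)}{f(n)}=e^{\alpha_0\lambda}\prod_i(1+\alpha_i\lambda),\qquad\alpha_0+\sum_i\alpha_i=\bar r .$$

Since $1-y+y^2\ge e^{-y}$ for $y\geq0$, we have $|\mathcal Z(\lambda)|^2\ge e^{-s\bar r}$. Define $\mathcal Z'$ in the same way from $f'$. Then $\mathbb E[\mathcal Z'(\bar\lambda)\mathcal Z(\lambda)]=\langle e^{\bar\lambda A_x^+}e^{\lambda A_x^-}\rangle_{\mathbf h}$, which is bounded by Lemma 2.1(f).

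We next control the phase of $\mathcal Z'(\bar\lambda)\mathcal Z(\lambda)$. Let $\mathcal N(w)=w\,\partial_w\log\mathcal Z(w)$, and define $\mathcal N'$ likewise. On the arc $|w|=s$, $|\arg w|\le2\pi/3$, we have $|\mathcal N(w)|\le2\mathcal N(s)$.

Consider the sources $h(h^\pm/h)^{z/t}$ with $|z|\le\frac12$. Together with $w$, all variables in (2.2) then lie in a sector of opening less than $\pi$. Hence $\operatorname{Im}\log\mathcal N(w)$ is bounded, and so is $\partial_z\log\mathcal N(w)$ for $|z|\le\frac14$. The same applies to $\mathcal N'$, and the two functions agree at $z=0$. Thus $\mathcal N'(w)=\mathcal N(w)(1+O(t))$ on the arc. Integration along the arc gives

$$|\arg\mathcal Z'(\bar\lambda)\mathcal Z(\lambda)|\le Ct\,\mathcal N(s).$$

We also have $\mathcal Z(2s)\ge e^{\mathcal N(s)/2}\mathcal Z(s)$. Take real parts and treat the event $\mathcal N(s)>c/t$ with this last inequality. Lemma 2.1(f) gives

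$$\tfrac12\,\mathbb E\big[|\mathcal Z'(\bar\lambda)\mathcal Z(\lambda)|;\ \mathcal N(s)\le c/t\big]\le e^{-0.9sM+\bar vs^2/2}+e^{-c/(2t)+5sM+2\bar vs^2}\le2e^{-0.7sM},$$

provided the constant in $\ell_0$ is small enough. On the event $\bar r\le M/4$ we have $\mathcal N(s)\le sM\le c/t$ and $|\mathcal Z'(\bar\lambda)\mathcal Z(\lambda)|\ge e^{-0.3sM}$. This event therefore has probability at most $4e^{-0.4sM}$.

For the second average, exchange the roles of $A^+_x$ and $A^-_x$. $\square$

*Proof of Proposition 4.1.*

**STEP I) Moments under $\mathfrak H(A)$.** Let $\ell\le\ell_0$, $q=\rho^2\ell^4$ and $\epsilon_\ell=q^{-C_2\ell}$, with $C_2$ large.

Suppose $r_x(n)\le\epsilon_\ell\sqrt\rho$. Outside the exceptional event of Lemma 5.3, some $z\in B_x$ has $r_z(n)>\sqrt\rho/8$. Then $n'=n+z$ satisfies $f(n'-z+x)\le8\epsilon_\ell f(n')$, so it is exceptional in Lemma 5.2. By (2.4), $\mu(n)\le Cn'_z\mu(n')/\rho$.

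Suppose instead $r_x(n)\ge\sqrt\rho/\epsilon_\ell$, and put $n'=n+x$. Then $\mu(n)\le Cn'_x\mu(n')/\rho$. Apart from the exceptional events of Lemmas 5.1 and 5.3, some $z\in B_x$ has $n_z'\le q$ and $n'_zf(n'-z)/f(n')>\sqrt\rho/8$. Necessarily $z\neq x$. Then $n''=n'-z$ is exceptional in Lemma 5.2 for the move from $x$ to $z$, and $\mu(n')\le Cq\,\mu(n'')$.

Using Lemma 5.1 for the factors $n'_x$ and $n'_z$, we conclude that

$$\mathbb P\big(r_x/\sqrt\rho\notin[\epsilon_\ell,\epsilon_\ell^{-1}]\big)\le Cq^Ce^{-c\rho\ell^2/A}. \tag{5.1}$$

For $\ell=1$, Lemmas 5.1 and 5.3 together with (2.4) also give, for $y\geq1$,

$$\mathbb P(r_x\le\sqrt\rho/8)\le Ce^{-c\rho/A},\qquad\mathbb P(r_x\ge y\sqrt\rho)\le Ce^{-c\rho/A}+Ce^{-cy}.$$

The bounds involving $h_z$ in Lemma 5.2, with (2.4), give the crude estimate $\mathbb E\,r_x^{\pm j}\le C_j(\rho^C/h_x)^j$. Use (5.1) up to $\ell_0$, and the crude estimate with the Cauchy–Schwarz inequality beyond. This yields

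$$\mathbb E\Big(\frac{r_x}{\sqrt\rho}\Big)^{\pm j}\le C_j+C\sum_{\ell\ge1}e^{C_j\ell\log(\rho\ell)-c\rho\ell^2/A}+C_j\Big(\frac{\rho^C}{h_x}\Big)^j\ell_0^Ce^{-c\rho\ell_0^2/A}. \tag{5.2}$$

For fixed $\rho$, this proves part (b) once $\mathfrak H(A)$ is known. For $t=0$ and $j\le6$, the right side of (5.2) is bounded independently of $A$ and $\rho$ as soon as $\rho\ge\rho_0(A)$.

**STEP II) The infrared bound under $\mathfrak H(A)$.** Let $t=0$ and $w_x=(\mathbb E|D_x\varphi|^{3/2})^{2/3}$. Hölder's inequality, (5.2) and admissibility give

$$\rho\big(\|\nabla w\|_2^2+L^{-2}\|w\|_2^2\big)\le C\mathcal E(\varphi),\qquad\mathbb E\,r_x|D_x\varphi|\le C\sqrt\rho\,w_x .$$

By Sobolev's inequality, $\rho\|w\|_6^2\le C\mathcal E(\varphi)$. Now (2.5) gives the bound on $\hat H^{-1}$ in part (a). The bound on $\hat H$ follows from the double commutator formula and $U\langle n_x\rangle\le C$. The third bound follows by the Cauchy–Schwarz inequality. In particular,

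$$\|\theta(\ell^{-3}1_{B_x})\Psi\|^2\le A_0\ell^{-2},$$

with $A_0$ independent of $A$ and $\rho$.

Let $x$ minimize $m_x$. The identity $\langle[a_x,H]\rangle=0$ gives

$$U\langle a_x^*a_xa_x\rangle\ge gm_x+h_x. \tag{5.3}$$

By Lemma 2.1(a), $m_x\langle a_x^*a_xa_x\rangle\le\langle n_x\rangle^2\le(m_x^2+A_0)^2$. Hence $m_x\ge\sqrt\rho-A_0/m_x$. For large $\rho$, this improves any bound $m_x\ge c\sqrt\rho$ to $m_x^2\ge\rho/2$.

**STEP III) Continuity.** For $h\equiv\sqrt\rho$ we have $\hat G_h(k,0)\le2m_h/h\le C$, so $\|\theta(u)\Psi\|^2\le C\|u\|_2^2$. Also, by Lemma 5.1 and $\mathbb Er_x^2=\langle n_x\rangle$,

$$\langle a_x^*a_xa_x\rangle=\mathbb E\,n_xr_x\le C\rho^{5/4}m_h^{1/2}.$$

So (5.3) gives $m_h\ge c\sqrt\rho$, and then $m_h^2\ge\rho/2$ as in Step II. After enlarging $A_0$, this profile satisfies $\mathfrak H(A_0)$.

For $\rho\geq\rho_0(2A_0)$, Step II shows that $\mathfrak H(2A_0)$ implies its own strict improvement. At fixed $L$ the admissible profiles form a connected set, and all quantities in $\mathfrak H$ depend continuously on the profile. Hence every admissible profile satisfies $\mathfrak H(A_0)$, and Steps I and II apply to it. $\square$

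### 5.2 Proof of Proposition 4.2

The argument is related to the discrete Bochner method of [BCDP] and to the theory of Lorentzian polynomials [BH]. For $\xi,\xi'\in\mathbb R^\Lambda$, put $r_n(\xi)=\sum_x\xi_xr_x(n)$ and

$$Q_n(\xi,\xi')=r_n(\xi)r_n(\xi')-\sum_{x,y}\xi_x\xi'_y\frac{f(n+x+y)}{f(n)},\qquad\gamma_x(n)=\frac{r_x(n+x)}{r_x(n)} .$$

We write $Q_n(\xi)=Q_n(\xi,\xi)$. If $e_x$ is the unit vector at $x$, then $Q_n(e_x)=r_x^2(1-\gamma_x)$.

**Lemma 5.4.** *The form $Q_n$ is nonnegative. Moreover*

$$4\mathfrak e^2Q_n\le Q_{n+z}\le Q_n,\qquad\text{where }\ \mathfrak e=\frac{f(n+3z)f(n)^2}{6f(n+z)^3}.$$

*Proof.* Let $F(\xi)=(e^{\xi\cdot a}f)(n)/f(n)$, so that $Q_n$ is minus the Hessian of $\log F$ at $0$. By (F3) and (F4), the polynomial approximants of $F$ satisfy

$$F(se_z+s'\xi)=\det(1+sS+s'W),$$

with $S\ge0$ and $W$ symmetric. Hence $Q_n(\xi)=\operatorname{tr}W^2\geq0$.

Diagonalize $S$, and let $\alpha_i$ be its eigenvalues, normalized so that $\sum\alpha_i=1$. Then $\mathfrak e$ is their third elementary symmetric function. Differentiating the determinant in $s$ gives

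$$Q_{n+z}(\xi)=\sum_{i,j}W_{ij}^2(1-\alpha_i-\alpha_j)+\Big(\sum_i\alpha_iW_{ii}\Big)^2\le\operatorname{tr}W^2 .$$

For $i\ne j$ we have $1-\alpha_i-\alpha_j\ge2\mathfrak e$, which handles the off-diagonal terms. With $w_i=W_{ii}$, the diagonal terms add up to

$$\sum_i(1-\alpha_i)w_i^2-\sum_{i<j}\alpha_i\alpha_j(w_i-w_j)^2 .$$

Since $\alpha_i\alpha_j(w_i-w_j)^2\le(\alpha_i+\alpha_j)(\alpha_jw_i^2+\alpha_iw_j^2)$, this is at least $2\mathfrak e\sum(1-\alpha_i)w_i^2\ge4\mathfrak e^2\sum w_i^2$. The inequalities pass to the limit. $\square$

*Proof of Proposition 4.2.* Let $u(x,\tau)$ be bounded and supported in $S$ and in a bounded time interval. Let $F(\tau,n)$ be the operator $\sum_zu(z,\tau)A_z^+A_z^-$ applied to $f$ and divided by $f$. Thus

$$F=\sum_zu(z,\tau)\,\ell^{-6}\sum_{x,y\in B_z}F_{xy},\qquad F_{xy}(n)=\frac{n_xf(n-x+y)}{f(n)}.$$

Put $\varphi(\tau,n)=\mathbb E[\int_\tau^\infty F\mid n_\tau=n]$, so that $\mathcal D\varphi=-F$.

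**STEP I) Evolution equations.** Define $(\mathsf A\xi)_y=\sum_{x\sim y}\xi_x-(D_yV)\xi_y$ and $\mathsf P_n(\xi)=\sum_x\xi_xr_xD_x\varphi$. For any function $w(\tau,n)$, the expression $f\,\mathcal D(w/f)$ is the left side of the linear evolution equation of $f$, evaluated on $w$. Apply this to $f(\cdot+x)$, $f(\cdot+x+y)$ and $(f\varphi)(\cdot+x)$. For fixed $\xi$ we obtain

$$\mathcal Dr(\xi)=-r(\mathsf A\xi)-\sum_xh^+_x\xi_x ,$$

$$\mathcal DQ(\xi)=-2Q(\xi,\mathsf A\xi)+\sum_ec_e(\nabla_er(\xi))^2-U\sum_x\gamma_xr_x^2\xi_x^2 , \tag{5.4}$$

$$\mathcal D\mathsf P(\xi)=-\mathsf P(\mathsf A\xi)-\sum_x\xi_xr_xD_xF-\sum_ec_e\nabla_er(\xi)\,\nabla_e\varphi . \tag{5.5}$$

We record crude bounds at fixed $L$ and $h$; they justify the use of Dynkin's formula below. By Lemma 2.1(a), $r_x(n)\le r_x(0)$, so births occur at a bounded rate. Letting an additional particle die within time $1/(1+|n|)$ shows that $1/r_x(n)$ grows at most linearly in the particle number $|n|$. Hence $c_e$, $\gamma_x^{-1}$, $F$ and $\varphi$ are polynomially bounded in $|n|$.

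We also have $D_xr(\xi)=-Q(\xi,e_x)/r_x$. For a hop from $x$, or a death at $x$, the Cauchy–Schwarz inequality therefore gives

$$(\nabla_er(\xi))^2\le Q_{n^e}(\xi)+Q_n(\xi)/\gamma_x(n^e).$$

For a birth it gives $(\nabla_er(\xi))^2\le Q_n(\xi)$. Insert this in (5.4), and integrate at fixed $n$ along $\dot\xi=\mathsf A\xi$ for a polynomially short time. Since $Q\ge0$ at the final time, $Q_n$ is positive definite with a polynomially bounded inverse. All moments of $|n|$ are finite by Lemma 5.1.

**STEP II) The Bochner inequality.** Define

$$\mathcal K(\tau,n)=\max_\xi\,\big[2\mathsf P_n(\xi)-Q_n(\xi)\big]\ge0 .$$

Its maximizer $\xi_n$ satisfies $\mathsf P_n=Q_n(\xi_n,\cdot)$.

Fix $n$ and put $\pi(n')=\varphi(n')+r_{n'}(\xi_n)$. Then $D_x\pi(n')=Q_{n'}(\xi_{n'}-\xi_n,e_x)/r_x(n')$, and in particular $D\pi(n)=0$. So $\pi$ does not change under a birth at $n$. For $n'=n-x$ or $n'=n-x+y$ with arbitrary $y$, we have $\pi(n')-\pi(n)=-D_x\pi(n')$. Hence

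$$|\pi(n')-\pi(n)|^2\le(1-\gamma_x(n'))\,Q_{n'}(\xi_{n'}-\xi_n). \tag{5.6}$$

To compute $\mathcal D\mathcal K$, apply (5.4) and (5.5) at $\xi=\xi_n$, and add the gain from maximizing again after each jump. The terms containing $\mathsf A$ cancel. With $\xi=\xi_n$ we get

$$\mathcal D\mathcal K=\sum_ec_e\Big[(\nabla_e\varphi)^2-(\nabla_e\pi)^2+Q_{n^e}(\xi_{n^e}-\xi_n)\Big]+U\sum_x\gamma_xr_x^2\xi_x^2-2\sum_x\xi_xr_xD_xF .$$

Define the dissipation

$$\mathfrak D=\mathbb E\int d\tau\Big[\sum_ec_e(\nabla_e\varphi)^2+\sum_{e:\,x\to y}c_e\gamma_x(n^e)\,Q_{n^e}(\xi_{n^e}-\xi_n)+U\sum_x\gamma_xr_x^2\xi_x^2\Big],$$

where the middle sum runs over hops. We integrate from a finite initial time, which is sent to $-\infty$ at the end. Since $\mathcal K\ge0$, and $\mathcal K=0$ at late times, Dynkin's formula and (5.6) give

$$\mathfrak D\le2\,\mathbb E\int d\tau\sum_x\xi_xr_xD_xF . \tag{5.7}$$

**STEP III) The right side of (5.7).** With $n'=n-x+y$, a direct computation gives

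$$\sum_w\xi_wr_wD_wF_{xy}=\xi_xr_y+F_{xy}\big[(\pi(n')-\pi(n))-(\varphi(n')-\varphi(n))\big].$$

By (2.4), $\mathbb E[F_{xy}(n)\,\Phi(n-x)]=\mathbb E[r'_xr_y\,\Phi]$ for every function $\Phi$. We therefore work with the configuration $X=n-x$.

Join $x$ to $y$ by a lattice path $x=x_0,\dots,x_j=y$ inside $B_z$, with $j\le3\ell$. Telescope the difference of $\varphi$ along this path. For the difference of $\pi$, use (5.6) and Lemma 5.4:

$$|\pi(X+y)-\pi(X+x)|\le Q_X(\xi_{X+y}-\xi_{X+x})^{1/2}\le\sum_{i<j}\frac1{2\mathfrak e_i}\,Q_{X+x_{i+1}}(\xi_{X+x_{i+1}}-\xi_{X+x_i})^{1/2}.$$

Here $\mathfrak e_i$ is the number $\mathfrak e$ for the configuration $X$ and the site $x_{i+1}$.

Every resulting term is the square root of one term of $\mathfrak D$, times a weight. Each weight is a product of boundedly many factors $r_w^{\pm1}$, $r_w'^{\pm1}$ or their square roots, with $w\in B_z$, evaluated at $X$ plus at most two particles in $B_z$. By Proposition 4.1(b), Lemma 5.1, (2.4) and Hölder's inequality, these weights have bounded second moments.

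The Cauchy–Schwarz inequality now bounds the contribution of $z$ at time $\tau$ by $C|u(z,\tau)|\,\ell^{1/2}\,\mathfrak d_z(\tau)^{1/2}$. Here $\mathfrak d_z(\tau)$ is the expected dissipation rate inside $B_z$. Since $\int\sum_z\mathfrak d_z\le\ell^3\mathfrak D$, (5.7) gives $\mathfrak D\le C\ell^2\|u\|_2\,\mathfrak D^{1/2}$, where the norm is taken over space and time.

The first term of $\mathfrak D$ is the expected quadratic variation of the martingale associated with $\int F$. Therefore

$$\operatorname{Var}\Big(\int F\,d\tau\Big)\le\mathfrak D\le C\ell^4\|u\|_2^2 . \tag{5.8}$$

For static sources, take $u$ constant in time on $[0,T]$, divide by $2T$, and let $T\to\infty$. This proves part (a).

**STEP IV) The response.** Put $\phi^\pm=\log(h^\pm/h)$ and interpolate with the sources $he^{s\phi^\pm}$, $0\le s\le1$. This tilts the path measure by $e^{sY}$, where $Y$ is the sum of $\phi^-$ over births and of $\phi^+$ over deaths. By Lemma 2.1(a) and the Schur test,

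$$\operatorname{Var}Y\le C\int d\tau\sum_{x,\pm}h_x(\phi_x^\pm)^2 .$$

Let $\varphi^Y=\partial_s\log f_\tau$. It is the conditional expectation of the part of $Y$ after time $\tau$. Then

$$\partial_s\int\sum_zu\,P_z=\operatorname{Cov}\Big(\int F,\,Y\Big)+\mathbb E\int\sum_zu\,\ell^{-6}\sum_{x,y\in B_z}F_{xy}\big(\varphi^Y(n-x+y)-\varphi^Y(n)\big).$$

By (5.8), the first term is at most $C\ell^2\|u\|_2\sqrt{\operatorname{Var}Y}$. The martingale associated with $Y$ jumps by $\nabla_e\varphi^Y$ at each hop, so

$$\mathbb E\int\sum_{\rm hops}c_e(\nabla_e\varphi^Y)^2\le\operatorname{Var}Y .$$

The telescoping of Step III therefore gives the same bound for the second term. Integrate over $s$ and take the supremum over $u$ to obtain part (b). $\square$
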